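# Exact asymptotics of the Dirichlet process posterior under interval censoring case 1

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the estimation of a distribution function from current status data with a Dirichlet process prior. The posterior is known to contract at least at the rate $(\log n/n)^{1/3}$, whereas maximum likelihood attains $n^{-1/3}$. We prove that the logarithm cannot be removed, and we find the exact asymptotic loss. At every interior point, the normalized error of the Bayes estimator converges to a uniform law. The posterior spread is of smaller order than this error, so the coverage of credible intervals and credible balls tends to zero. A gamma prior on the precision parameter restores the rate $n^{-1/3}$. The proofs treat the posterior as a penalized mean square regression method.

## 1. Introduction

Suppose that an event occurs at a time $X$ with distribution function $F_0$, and that the subject is inspected once, at a time $U$ independent of $X$. Only $U$ and $\delta=\mathbb I_{(X\le U)}$ are recorded. This is interval censoring case 1, also called the current status model. It is also the model of quantal bioassay, where $U$ is a dose and $X$ a tolerance. The nonparametric maximum likelihood estimator (NPMLE) converges at the rate $n^{-1/3}$, both pointwise (Groeneboom and Wellner, 1992) and in $\mathbb L^2$ (van de Geer, 1993).

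The standard Bayesian method puts a Dirichlet process prior (Ferguson, 1973) on the distribution function. Its use for these data goes back to Ramsey (1972) and Antoniak (1974), and algorithms are given by Gelfand and Kuo (1991) and Doss (1994). For complete or right-censored data, the posterior satisfies a Bernstein–von Mises theorem, so credible intervals are asymptotic confidence intervals (Lo, 1983; Kim and Lee, 2004).

Much less is known for current status data. Ghosal and van der Vaart (2007, 2017) prove the upper bound $(\log n/n)^{1/3}$ for the contraction rate in Hellinger distance. For the related Dirichlet mixtures of uniform densities, Salomond (2014) obtains the same global bound, and Jongbloed, van der Meulen and Pang (2021) obtain slower pointwise bounds. To our knowledge, three questions have remained open. Does the logarithm come from the prior or from the proof? What is the limit law of the Bayes estimator? Do its credible intervals cover the truth?

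Such questions have been answered for other procedures. For Gaussian priors, Castillo (2008) gives lower bounds on contraction rates, and Cox (1993) and Knapik, van der Vaart and van Zanten (2011) exhibit failures of coverage. Chakraborty and Ghosal (2021) find conservative coverage for a conjugate posterior projected on monotone functions. These results do not apply to the Dirichlet posterior, which is not conjugate here.

We answer the three questions. Our analysis parallels the idea of Brunel and Comte (2009), whose projection device we use in Lemma 5.1. Since $\mathbb E(\delta\mid U)=F_0(U)$, the problem is a regression. It can be handled by a mean square contrast whose random part is linear in the candidate function, together with a penalty proportional to the dimension. We show that the Dirichlet posterior concentrates on near minimizers of a criterion of this kind, but with a penalty too large by a factor $\log n$. The bias then dominates, and the posterior settles on one locally regular staircase.

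Several other devices are borrowed. The count of atoms is due to Muliere and Tardella (1998), and the uniform error of a fine staircase is classical in quantization (Bennett, 1948). To pass from spatial averages to a fixed point, we combine the splitting of Nummelin (1978) with the exchange argument of van den Berg (1993). The posterior variance is bounded by Gaussian integration by parts, as is usual for spin glasses.

Section 2 gives the assumptions and the estimators. Section 3 contains the results for the Dirichlet prior, and Section 4 treats a random precision. The proofs are gathered in Section 5.

## 2. Definition of the estimators

### 2.1. Model and assumptions

We observe independent copies $(U_i,\delta_i)$, $1\le i\le n$, of $(U,\delta)$. Time is rescaled so that inspections take place in $[0,1]$. Under the prior, $F$ is the distribution function of a Dirichlet process $DP(\alpha)$, where $\alpha$ is a fixed finite measure on $\mathbb R$. We assume the following, for some $\beta\in(0,1]$.

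**[A1]** On $[0,1]$, the density $g$ of $U$ and the derivative $f_0$ of $F_0$ exist and are positive and $\beta$-Hölder. Moreover $F_0(0)>0$ and $F_0(1)<1$.

**[A2]** The measure $\alpha$ charges $(-\infty,0]$ and $(1,\infty)$. Its restriction to $(0,1]$ has a density which is positive and $\beta$-Hölder on $[0,1]$.

Throughout, we write
$$L=\log n,\qquad \varepsilon_n=\Big(\frac Ln\Big)^{1/3},\qquad \sigma(t)=\Big(\frac{4F_0(t)(1-F_0(t))f_0(t)}{g(t)}\Big)^{1/3}.$$

### 2.2. The Bayes estimator

Put $\Delta=F-F_0$ and
$$s_i=\frac{\delta_i-F_0(U_i)}{F_0(U_i)(1-F_0(U_i))}.$$
Given the $U_i$, these variables are independent, centered and bounded, and $|s_i|\ge1$. The observations falling in an interval $I$ have log-likelihood ratio
$$\Lambda_I(F)=\sum_{U_i\in I}\log\big(1+s_i\Delta(U_i)\big).\tag{2.1}$$
The posterior $\Pi_n$ is the prior reweighted by $\exp\Lambda_{\mathbb R}$. We denote by $\hat F_n(t)$ and $\hat V_n(t)$ the posterior mean and variance of $F(t)$.

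The following picture motivates the proofs. Up to a constant, $-\Lambda_{\mathbb R}(F)$ is close to a weighted mean square contrast. The prior probability of having $D$ sizeable jumps is roughly $D^{-D}$, and the relevant $D$ are close to $n^{1/3}$. The posterior should therefore favor minimizers of
$$\frac1{2n}\sum_{i=1}^n\frac{(\delta_i-F(U_i))^2}{F_0(U_i)(1-F_0(U_i))}+\frac{\log n}{3}\,\frac Dn.\tag{2.2}$$

### 2.3. Remark about the NPMLE

The NPMLE $\tilde F_n$ is our benchmark. Groeneboom and Wellner (1992) prove that
$$n^{1/3}\big(\tilde F_n(t)-F_0(t)\big)\xrightarrow{d}\sigma(t)Z,\tag{2.3}$$
where $Z$ is the location of the maximum of a two-sided Brownian motion minus $u^2$.

## 3. Study of the Dirichlet posterior

### 3.1. Convergence results at one point

We begin with a uniform bound.

**Proposition 3.1.** *Assume [A1]–[A2] and let $0<\tau<1/2$. There is a constant $A$ such that, with probability tending to one,*
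$$\Pi_n\Big(\sup_{\tau\le t\le1-\tau}|F(t)-F_0(t)|>A\varepsilon_n\Big)\le\frac1n.$$

A logarithm is expected in a supremum norm. Our main result shows that it is already present at each point.

**Theorem 3.1.** *Assume [A1]–[A2], and let $Y$ be uniform on $[-1/2,1/2]$. For every $t\in(0,1)$,*
$$\Big(\frac n{\log n}\Big)^{1/3}\big(\hat F_n(t)-F_0(t)\big)\xrightarrow{d}\sigma(t)Y,\qquad \Big(\frac n{\log n}\Big)^{2/3}\hat V_n(t)\xrightarrow{\mathbb P}0.$$

**Remark 3.1.** The scale $\sigma(t)$ is the same as in (2.3), with $Z$ replaced by $(\log n)^{1/3}Y$. In particular, the NPMLE is closer to $F_0(t)$ than the Bayes estimator with probability tending to one.

### 3.2. Exact contraction rate

Fix $0<a<b<1$, and let $\|\cdot\|$ be the norm of $\mathbb L^2([a,b])$.

**Theorem 3.2.** *Assume [A1]–[A2] and put $r_*=\|\sigma\|/\sqrt{12}$. For every $\kappa>0$,*
$$\Pi_n\Big((r_*-\kappa)\varepsilon_n\le\|F-F_0\|\le(r_*+\kappa)\varepsilon_n\Big)\xrightarrow{\mathbb P}1.$$
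*Moreover $\varepsilon_n^{-1}\|\hat F_n-F_0\|\to r_*$ and $\varepsilon_n^{-2}\int_a^b\hat V_n\to0$ in probability.*

The Hellinger distance between the laws of $(U,\delta)$ under $F$ and $F_0$ is at least a constant times $\|F-F_0\|$. The rate of Ghosal and van der Vaart is therefore sharp at every $F_0$ satisfying [A1].

### 3.3. Application to credible sets

**Corollary 3.1.** *Assume [A1]–[A2], and fix $t\in(0,1)$ and a level $1-\kappa\in(0,1)$. The probability that the equal-tailed credible interval for $F(t)$ contains $F_0(t)$ tends to zero. So does the probability that the credible $\|\cdot\|$-ball centered at $\hat F_n$ contains $F_0$. Both statements remain true if the sets are dilated by any fixed factor.*

*Proof.* By Chebyshev's inequality, the interval lies within $(2\hat V_n(t)/\kappa)^{1/2}=o_{\mathbb P}(\varepsilon_n)$ of $\hat F_n(t)$. The limit law in Theorem 3.1 has no atom at zero, which gives the first claim. By Markov's inequality, the squared radius of the ball is at most $\kappa^{-1}\int_a^b\hat V_n=o_{\mathbb P}(\varepsilon_n^2)$, and Theorem 3.2 gives the second claim. A fixed dilation does not affect these orders. □

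## 4. Study of the posterior with a random precision

The penalty in (2.2) is large because the total mass of $\alpha$ stays fixed while the number of jumps grows. A common practice, following Escobar and West (1995), is to give this mass a gamma prior. This is enough to remove the logarithm.

**Theorem 4.1.** *Assume [A1], and let $\bar\alpha$ be a probability measure satisfying [A2]. Let $M$ have any fixed gamma distribution, and let the prior given $M$ be $DP(M\bar\alpha)$. Then, for some constant $A$, the posterior probability of*
$$\int_0^1(F-F_0)^2>A\,n^{-2/3}$$
*tends to zero in probability.*

**Concluding remarks.** With a fixed precision, the Dirichlet prior loses a factor $(\log n)^{1/3}$ against the NPMLE, and its credible sets are asymptotically too small. Several error terms in the proofs decrease only as powers of $\log n$, so the limits should not be read as numerical approximations for moderate samples. Theorem 4.1 concerns the global rate only. We make no claim about coverage under a random precision.

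## 5. Proofs

We write $\varepsilon=\varepsilon_n$ and take $n$ large. The positive constants $c,C$ may depend on $F_0$, $g$, the prior, and the point or interval considered.

The map $t\mapsto\alpha((0,t])/\alpha((0,1])$, extended by the identity outside $[0,1]$, is an increasing change of time. It preserves [A1]–[A2] and the value of $\sigma$ at corresponding points. We may therefore assume that $\alpha$ has constant density on $(0,1]$. Only Theorem 3.2 is affected by the Jacobian, and we prove it with a continuous weight.

### 5.1. Classical tools

The first two facts concern $P\sim DP(\alpha)$; see Ghosal and van der Vaart (2017), Chapter 4.

**(D1)** Take a finite partition into sets of positive $\alpha$-measure. The vector of their $P$-masses is Dirichlet, with the $\alpha$-masses as parameters. The normalized restrictions of $P$ are Dirichlet processes with the restricted base measures. All these objects are independent.

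Consequently the posterior has a Markov property. Given $P$ outside an interval $I$, the normalized restriction of $P$ to $I$ follows $DP(\alpha|_I)$ reweighted by $\exp\Lambda_I$.

**(D2)** The measure $P$ is purely atomic. If $\alpha$ has total mass $M$, the least number of atoms carrying mass at least $1-1/n$ is stochastically smaller than $1+\mathrm{Poisson}(ML)$.

Indeed, in the stick-breaking construction, the negative logarithms of the successive remaining masses form a Poisson process of rate $M$ (Muliere and Tardella, 1998).

**(S)** Let $\xi_k$ be independent, centered and bounded. There are a Brownian motion $B$ and stopping times $0=\tau_0\le\tau_1\le\cdots$ with independent increments such that $(B(\tau_k))_k$ has the law of the partial sums of the $\xi_k$. Moreover $\mathbb E(\tau_k-\tau_{k-1})=\mathbb E\xi_k^2$ and $\mathbb E(\tau_k-\tau_{k-1})^2\le4\mathbb E\xi_k^4$. This is Skorokhod's embedding (Billingsley, 1995, Section 37).

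### 5.2. Proof of Proposition 3.1

Let $J=\lceil1/\varepsilon\rceil$ and $t_j=j/J$ for $0\le j\le J$, with $t_{-1}=-\infty$ and $t_{J+1}=\infty$. Put $I_j=(t_{j-1},t_j]$ and $d_j=|\Delta(t_j)|/\varepsilon$, so that $d_{-1}=d_{J+1}=0$.

By Bernstein's inequality and Hoeffding's maximal inequality, the following holds with probability tending to one. Each $I_j$, $1\le j\le J$, contains between $cn\varepsilon$ and $Cn\varepsilon$ inspection times. Within each of these cells, the partial sums of the $s_i$, ordered by $U_i$, are bounded by $C\sqrt{n\varepsilon L}=CL/\varepsilon$. We work on this event.

The variation of $\Delta$ on $I_j$ is at most $\varepsilon(C+d_{j-1}+d_j)$. Summation by parts gives, for every $F$,
$$\Big|\sum_{U_i\in I_j}s_i\Delta(U_i)\Big|\le CL(1+d_{j-1}+d_j),\qquad1\le j\le J.\tag{5.1}$$
Let $1\le j<J$. If $\Delta(t_j)>0$, monotonicity gives $\Delta\ge(d_j-C)\varepsilon$ on $I_{j+1}$. Otherwise $\Delta\le-(d_j-C)\varepsilon$ on $I_j$. Hence
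$$\sum_{U_i\in I_j\cup I_{j+1}}\Delta(U_i)^2\ge cL(d_j-C)_+^2.\tag{5.2}$$

Let $A_0\ge1$ be a large constant, on which $c,C$ do not depend. Consider $p<q$ such that $[t_p,t_q]$ meets $[\tau/2,1-\tau/2]$. Put $r=q-p$, $I=(t_p,t_q]$ and
$$E_{p,q}=\{d_p\le A_0,\ d_q\le A_0,\ d_j>A_0\text{ for }p<j<q\}.$$
We bound the posterior probability of $E_{p,q}$ given $F$ outside $I$. We may assume $d_p,d_q\le A_0$.

*Numerator.* We use $\log(1+z)\le z-cz^2$ for $-1\le z\le C$, and sum (5.1) and (5.2). On $E_{p,q}$, each index $p<j<q$ other than $0$ and $J$ contributes at most $-cLA_0^2$. If $0$ or $J$ lies strictly between $p$ and $q$, then $r\ge\tau J/2$, and the corresponding $d_j$ is at most $1/\varepsilon\le Cr$. Thus, on $E_{p,q}$,
$$\Lambda_I\le CL(r+A_0)-cLA_0^2(r-3).$$

*Denominator.* Let $F^*$ be $F_0$ truncated to $[F(t_p),F(t_q)]$. Suppose that $|F(t_j)-F^*(t_j)|\le\varepsilon$ for $p<j<q$. Since $f_0\ge c$, we then have $d_j\le1$ for all $p\le j\le q$, except for at most $CA_0$ indices at which $d_j\le A_0+1$. Using (5.1) and $\log(1+z)\ge z-z^2$ for $|z|\le1/2$, we get
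$$\Lambda_I\ge-CL\sum_{j=p}^q(1+d_j)^2\ge-CL(r+A_0^3).$$

This event has conditional prior probability at least $e^{-CrL}$. To see this, note that the $r$ normalized increments of $F$ are Dirichlet, with parameters in $[c\varepsilon,C]$. The values $F^*(t_j)$ define a target point of the simplex. Let every coordinate, except one with largest target, exceed its target by an amount in $[\varepsilon^4,2\varepsilon^4]$. This region lies in the event and has volume $\varepsilon^{4(r-1)}$. All coordinates are at least $\varepsilon^4$ on it, so the density is at least $\varepsilon^{Cr}$ there.

*Conclusion.* We have shown that
$$\Pi_n(E_{p,q})\le\exp\big\{CL(r+A_0^3)-cLA_0^2(r-3)\big\}.$$
Fix $A_0$ with $cA_0^2\ge2C$. There is then a constant $r_0$ such that the bound is at most $n^{-3}$ for $r\ge r_0$. There are fewer than $n^2$ pairs $(p,q)$. So, outside a set of posterior probability $1/n$, every grid point of $[\tau/2,1-\tau/2]$ lies between two indices with $d_j\le A_0$ that are at most $r_0$ apart. The monotonicity of $F$ completes the proof. □

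### 5.3. Proof of Theorem 3.1

Fix $t\in(0,1)$ and put
$$\sigma=\sigma(t),\qquad\lambda=\frac{\sigma}{f_0(t)},\qquad\theta=\frac\beta{20},\qquad N=\frac{n^\theta}\lambda,\qquad m=\alpha((0,1])\lambda\varepsilon.$$
Note that $\log m=-L/3+O(\log L)$. We shall examine $F$ near $t$ through the path
$$v_F(u)=\frac{F(t+\lambda\varepsilon u)-F_0(t)}{\sigma\varepsilon}-u,\qquad|u|\le N.\tag{5.3}$$
We first study a Gaussian model for this path, and return to the data in Section 5.3.5.

#### 5.3.1. A stationary Gaussian model

Let $W$ be a two-sided Brownian motion. Let $I=(u_0,u_0+T]$, and let $x,y$ satisfy $w:=T+y-x>0$. We denote by $Q_I^{x,y}$ the law of
$$v(u)=x+wP((u_0,u])-(u-u_0),\qquad P\sim DP(m\,\mathrm{Leb}|_I).$$
This path goes from $x$ to $y$, jumps upwards, and otherwise decreases at unit speed. Define
$$H_I(v)=2\sqrt L\int_Iv\,dW-2L\int_Iv^2,\qquad\mathcal Z_I(x,y)=\int e^{H_I}dQ_I^{x,y},\qquad dG_I^{x,y}=\frac{e^{H_I}\,dQ_I^{x,y}}{\mathcal Z_I(x,y)}.$$
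The stochastic integral is defined pathwise, by parts. By (D1), the conditional law under $G_I^{x,y}$ of the path on a subinterval, given the rest, is again of this form.

The linear part of $H_I$ is controlled by projection on a space of histograms. Put $\eta=L^{-1/4}$.

**Lemma 5.1.** *For $1\le T\le n$, there is a random variable $R_I\ge0$ with $\mathbb ER_I\le CTL^{3/4}$ such that, for every $v$ of variation at most $3T$,*
$$2\sqrt L\,\Big|\int_Iv\,dW\Big|\le2\eta L\int_Iv^2+R_I.$$

*Proof.* Divide $I$ into $D=\lceil T\sqrt L\rceil$ equal cells, and let $\bar W$ interpolate $W$ linearly between their endpoints. Then
$$\int_Iv\,dW=\int_Iv\bar W'-\int_I(W-\bar W)\,dv.$$
The inequality therefore holds with
$$R_I=\frac1{2\eta}\int_I(\bar W')^2+6T\sqrt L\,\sup_I|W-\bar W|.$$
The integral is a chi-square variable with $D$ degrees of freedom. The supremum runs over $D$ Brownian bridges, so its mean is at most $C((T/D)\log2D)^{1/2}\le CL^{1/4}$. □

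#### 5.3.2. The penalized contrast

Let $K(v)$ be the least number of jumps of $v$ whose removal leaves a total jump size at most $w/n$. The local version of (2.2) is
$$\gamma_I(v)=2\int_Iv^2+\frac{K(v)}3.$$

Let $\varphi$ be a bounded continuous probability density with distribution function $\Phi$. Since $P$ is purely atomic, the chain rule gives
$$\begin{aligned}\int_I\varphi(v)&=\Phi(x)-\Phi(y)+\sum_{u\in I}\big[\Phi(v(u))-\Phi(v(u-))\big]\\&\le\Phi(x)-\Phi(y)+K(v)+\|\varphi\|_\infty w/n.\end{aligned}\tag{5.4}$$
We use in particular $\varphi_0(z)=6(1/4-z^2)_+$, with distribution function $\Phi_0$, and we set
$$\gamma_I^*(x,y)=\frac T2+\frac{\Phi_0(y)-\Phi_0(x)}3.$$

**Lemma 5.2.** *Let $A\ge1$. The following holds for $n$ large, for all $|x|,|y|\le A$ and $20A\le T\le n^{1/4}$.*

*(i) $Q_I^{x,y}$-almost surely, $\gamma_I(v)\ge\gamma_I^*(x,y)-T/n$.*

*(ii) For every real $z$,*
$$\log\int_{\{\gamma_I\ge z\}}e^{H_I}dQ_I^{x,y}\le-(1-\eta)L\big(z-\tfrac13\big)+R_I+T.$$

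*(iii) With $e=C_A$,*
$$\log\mathcal Z_I(x,y)\ge-L\big(\gamma_I^*(x,y)-\tfrac13+e\big)-R_I-C_ATL^{3/4}.$$
*If $|x|,|y|\le1/2+1/T$, one can take $e=C_0/T$, where $C_0$ is a numerical constant.*

*Proof.* We have $0.9T\le w\le1.1T$, so Lemma 5.1 applies to all paths.

(i) Integrate the inequality $2v^2\ge1/2-\varphi_0(v)/3$ over $I$ and apply (5.4).

(ii) Put $\mu=(1-\eta)L/3$. Lemma 5.1 gives $H_I\le R_I-(1-\eta)L\gamma_I+\mu K$. By (D2),
$$\int e^{\mu K}dQ_I^{x,y}\le\exp(\mu+mTLe^\mu).$$
This is at most $e^{\mu+T}$, because $mLe^\mu\le CL^{4/3}\exp(-L^{3/4}/3)\to0$.

(iii) We take $u_0=0$. We construct a nearly optimal staircase and bound the prior mass of a neighborhood of it.

*The staircase.* Let $k=\lfloor w/(1+2/T)\rfloor$ and $h=w/k$. Then $T/2\le k\le1.1T$ and $1+2/T\le h\le1+5/T$. Put
$$u_j^*=x+(j-\tfrac12)h,\qquad v^*(u)=x-u+h\,\#\{1\le j\le k:u_j^*\le u\}.$$
On $[x,T+y]$, the function $v^*$ runs through $k$ periods of a sawtooth with range $[-h/2,h/2]$. On $I$ it is bounded by $A+1$. Hence $2\int_I(v^*)^2\le kh^3/6+C_A$. Moreover,
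$$\frac{kh^3}6+\frac k3=w\Big(\frac{h^2}6+\frac1{3h}\Big)\le\frac w2\big(1+(h-1)^2\big)\le\frac{T+y-x}2+\frac{14}T.$$

If $|x|,|y|\le1/2+1/T$, then $|x|,|y|\le h/2$, and direct integration gives
$$2\int_I(v^*)^2=\frac{kh^3}6+\frac23(x^3-y^3).$$
For $|z|\le1/2+1/T$ we also have $\Phi_0(z)/3=1/6+z/2-2z^3/3+O(T^{-2})$. In both cases of (iii), it follows that
$$2\int_I(v^*)^2+\frac k3\le\gamma_I^*(x,y)+e.\tag{5.5}$$

*A neighborhood.* Let $\zeta=1/L$, and let $u_j$ be the point of $[j\zeta,T-(k-j)\zeta]$ nearest to $u_j^*$. The intervals $J_j=(u_j-\zeta,u_j]$ are disjoint, increasing and contained in $I$. At most $C_A$ of the $u_j$ differ from $u_j^*$, and these lie within $C_A\zeta$ of an endpoint of $I$.

Let $q_0$ be the $P$-mass outside the $J_j$, and put $q_j=P(J_j)/(1-q_0)$. Consider the event
$$\mathcal B=\Big\{q_0\le\frac\zeta k,\quad\Big|q_1+\dots+q_j-\frac jk\Big|\le\frac\zeta k\ \text{ for }1\le j<k\Big\}.$$
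On $\mathcal B$, we have $|v-v^*|\le4\zeta$ outside a set of measure $C_AT\zeta$, and $|v-v^*|\le C_A$ everywhere. Therefore
$$2\int_Iv^2\le2\int_I(v^*)^2+C_AT\zeta.\tag{5.6}$$

*Its mass.* Put $a=m\zeta$ and $b=mT-ka$. The variable $q_0$ is $\mathrm{Beta}(b,ka)$. It is independent of $(q_1,\dots,q_k)$, which is $\mathrm{Dirichlet}(a,\dots,a)$. We use $mTL\to0$, and $1/(2z)\le\Gamma(z)\le1/z$ for $0<z\le1$. First,
$$\mathbb P(q_0\le\zeta/k)\ge\frac{ka}{2mT}\Big(\frac\zeta k\Big)^b\ge c\zeta.$$
Next, since $\prod_{j=1}^k q_j\le k^{-k}$, the Dirichlet density is at least $a^{k-1}k^{k(1-a)}/(2k)$. The conditions on the partial sums define a cube of volume $(2\zeta/k)^{k-1}$ inside the simplex. Thus
$$Q_I^{x,y}(\mathcal B)\ge c\zeta(m\zeta^2)^{k-1}\ge\exp\{-(k-1)L/3-CT\log L\}.$$
Finally, $H_I\ge-2(1+\eta)L\int_Iv^2-R_I$ by Lemma 5.1. Integrating over $\mathcal B$ and using (5.5) and (5.6) gives (iii). □

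**Lemma 5.3.** *Let $T\to\infty$ with $T\le n^{1/4}$. Let $\chi$ be bounded and continuous, or let $\chi(z)=z^2$. For all $A\ge1$ and $\kappa>0$,*
$$\sup_{|x|,|y|\le A}G_I^{x,y}\Big(\Big|\frac1T\int_I\chi(v)-\mathbb E\chi(Y)\Big|>\kappa\Big)\xrightarrow{\mathbb P}0.$$

*Proof.* For $\kappa'>0$, parts (ii) and (iii) of Lemma 5.2 give, uniformly in $x,y$,
$$\log G_I^{x,y}\big(\gamma_I\ge(\tfrac12+\kappa')T\big)\le-\kappa'LT(1+o_{\mathbb P}(1)).$$
It is thus enough to show that $T^{-1}\int_I\chi(v)\to\mathbb E\chi(Y)$ along any deterministic sequence of paths with $\limsup\gamma_I(v)/T\le1/2$.

The occupation measures of such paths have bounded second moments. Pass to a subsequence along which they converge weakly and $K/T\to\nu$. By (5.4), the limit integrates every bounded continuous probability density to at most $\nu$. It therefore has a density bounded by $\nu$, and $\nu>0$. Its second moment is at least $1/(12\nu^2)$, with equality only for the uniform law on $[-1/(2\nu),1/(2\nu)]$. Consequently
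$$\frac12\ge\limsup\frac2T\int_Iv^2+\frac\nu3\ge\liminf\frac2T\int_Iv^2+\frac\nu3\ge\frac1{6\nu^2}+\frac\nu3\ge\frac12.$$
The last inequality is strict unless $\nu=1$. So the limit is the law of $Y$, and the second moments converge to $1/12$. □

#### 5.3.3. Influence of the boundary values

Let $\pi^{x,y}$ be the law of $v(0)$ under $G^{x,y}_{(-N,N]}$, and put $\pi_n=\pi^{0,0}$.

**Lemma 5.4.** *For every $A\ge1$, $\ \sup_{|x|,|y|\le A}\|\pi^{x,y}-\pi_n\|_{TV}\to0$ in probability.*

*Proof.* Fix $T_1>\max\{20,4(C_0+1)/\theta\}$. Let $p=\lfloor N/T_1\rfloor$ and $T=N/p\in[T_1,2T_1]$. Consider the blocks $I_j=((j-1)T,jT]$, $-p<j\le p$. By (D1), the values $z_j=v(jT)$, $|j|<p$, have a density proportional to $\prod_j\mathcal K_j(z_{j-1},z_j)$, where $z_{-p}=x$, $z_p=y$ and
$$\mathcal K_j(z,z')=(T+z'-z)^{mT-1}\,\mathcal Z_{I_j}(z,z')\,\mathbb I_{(T+z'-z>0)}.$$

*Splitting.* Call block $j$ regular if $R_{I_j}\le L^{7/8}$. By Markov's inequality, the number of other blocks is $o_{\mathbb P}(p)$. Let $S=[-1/2-1/T,1/2+1/T]$. For a regular block and $z,z'\in S$, Lemma 5.2, applied with $A=1$, gives
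$$\big|\log\mathcal Z_{I_j}(z,z')+L\big(\gamma^*_{I_j}(z,z')-\tfrac13\big)\big|\le(C_0+1)L/T.$$
Now $\gamma^*_{I_j}$ is a function of $z$ plus a function of $z'$, and the first factor of $\mathcal K_j$ varies by at most a factor $2$ on $S^2$. There is therefore a product kernel $\mathcal K_j^1(z,z')=\psi(z)\psi'(z')$, vanishing outside $S^2$, such that
$$\vartheta\,\mathcal K_j\le\mathcal K_j^1\le\mathcal K_j\ \text{ on }S^2,\qquad\vartheta=\tfrac12n^{-2(C_0+1)/T}.$$
Set $\mathcal K_j^1=0$ for the other blocks, and $\mathcal K_j^0=\mathcal K_j-\mathcal K_j^1$. Attach marks $\xi_j\in\{0,1\}$ to the blocks by giving values and marks a joint density proportional to $\prod_j\mathcal K_j^{\xi_j}(z_{j-1},z_j)$. This does not change the law of the values.

*Exchange.* Given $W$, take two independent marked chains, with boundary values $(x,y)$ and $(0,0)$. Let $\mathcal M$ be the event that there are blocks $j\le0$ and $j'\ge1$ on which both chains have mark $1$.

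On $\mathcal M$, choose $j$ and $j'$ nearest to the origin. Exchange between the chains the values $z_j,\dots,z_{j'-1}$ and the marks $\xi_{j+1},\dots,\xi_{j'-1}$. This is an involution of $\mathcal M$. It preserves the joint density, because $\mathcal K_j^1$ and $\mathcal K_{j'}^1$ are products. Since it exchanges the two values of $z_0$,
$$\|\pi^{x,y}-\pi_n\|_{TV}\le\mathbb P(\mathcal M^c\mid W).$$

*Probability of $\mathcal M$.* Recall that $v(u)+u$ is nondecreasing. If $z_j\notin S$, then $|v|>1/2+1/(2T)$ on an interval of length $1/(2T)$ adjacent to $jT$. Apply Lemma 5.3 on $(-N,N]$ with $\chi(z)=(|z|-1/2)_+\wedge1$. It shows that each chain has at most $p/10$ values outside $S$, with conditional probability $1-o_{\mathbb P}(1)$, uniformly in $x,y$.

With conditional probability $1-o_{\mathbb P}(1)$, each side of the origin therefore has at least $p/3$ regular blocks whose four endpoint values lie in $S$. Given the values, the marks are independent, and on each such block both equal $1$ with probability at least $\vartheta^2$. Hence
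$$\mathbb P(\mathcal M^c\mid W)\le o_{\mathbb P}(1)+2e^{-p\vartheta^2/3}.$$
By the choice of $T_1$, we have $p\vartheta^2\ge cn^{\theta-4(C_0+1)/T_1}\to\infty$. □

#### 5.3.4. The limit in the Gaussian model

**Lemma 5.5.** *The measure $\mathbb E\pi_n$ converges weakly to the law of $Y$, and*
$$\mathbb E\iint(|z-z'|\wedge1)\,\pi_n(dz)\pi_n(dz')\to0.$$

*Proof.* We first prove both statements on average over a longer interval. Let $I=(-NL,NL]$ and $T=2NL$, and write $\langle\cdot\rangle$ for expectation under $G_I^{0,0}$. Let $\pi'_u$ be the law of $v(u)$ under this measure. By Lemma 5.3, $T^{-1}\int_I\mathbb E\pi'_u\,du$ converges weakly to the law of $Y$.

Relative entropy is nonnegative, so $\langle H_I\rangle\ge\log\mathcal Z_I(0,0)$. With Lemmas 5.1 and 5.2(iii), this gives
$$\mathbb E\Big\langle\int_Iv^2\Big\rangle\le CT.\tag{5.7}$$
For a fixed path $v$, Gaussian integration by parts gives
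$$\mathbb E\Big[\frac{e^{H_I(v)}}{\mathcal Z_I}\,2\sqrt L\int_Iv\,dW\Big]=4L\,\mathbb E\Big[\frac{e^{H_I(v)}}{\mathcal Z_I}\int_Iv\,(v-\langle v\rangle)\Big].$$
Integrate this identity with respect to $Q_I^{0,0}$, and bound the left side by Lemma 5.1 and (5.7). We obtain
$$\frac1T\int_I\mathbb E\,\mathrm{Var}(\pi'_u)\,du\le CL^{-1/4}.\tag{5.8}$$

It remains to remove the averaging. For $|u|\le NL-N$, let $\pi_{n,u}$ be the measure $\pi_n$ computed from $W(u+\cdot)-W(u)$. It has the same distribution as $\pi_n$. Conditioning on the path outside $(u-N,u+N]$ and using Lemma 5.4, we get, uniformly in $u$,
$$\mathbb E\|\pi'_u-\pi_{n,u}\|_{TV}\le o(1)+A^{-2}\,\mathbb E\big\langle v(u-N)^2+v(u+N)^2\big\rangle.$$
By (5.7), the average of the right side over $u$ is at most $o(1)+C/A^2$, and $A$ is arbitrary. The excluded values of $u$ form a fraction $1/L$ of $I$. The averaged weak convergence and (5.8) therefore give the two claims for $\pi_n$. □

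#### 5.3.5. Return to the observations

Let $\ell=\varepsilon n^\theta=\lambda\varepsilon N$ and $I_t=(t-\ell,t+\ell]$.

**Lemma 5.6.** *The data and $W$ can be constructed on one probability space so that, for every $A$,*
$$\sup_{F:\ |v_F(\pm N)|\le A}\big|\Lambda_{I_t}(F)-H_{(-N,N]}(v_F)\big|\xrightarrow{\mathbb P}0.$$

*Proof.* Put $\rho=g(t)/(F_0(t)(1-F_0(t)))$, so that $\rho\lambda\sigma^2=4$. By the choice of $\theta$, the quantity $\omega_n=n\ell^{3+\beta}$ tends to zero at a polynomial rate.

Define $\bar\Delta(t+\lambda\varepsilon u)=\sigma\varepsilon v_F(u)$. For the functions $F$ considered, the supremum norm and the variation of $\bar\Delta$ on $I_t$ are at most $C\ell$. The difference $\Delta-\bar\Delta$ does not depend on $F$ and is $O(\ell^{1+\beta})$. There are $O_{\mathbb P}(n\ell)$ observations in $I_t$. Expanding (2.1) gives, uniformly in $F$,
$$\Lambda_{I_t}(F)=\sum_{U_i\in I_t}s_i\bar\Delta(U_i)-\frac12\sum_{U_i\in I_t}s_i^2\bar\Delta(U_i)^2+O_{\mathbb P}(\omega_n^{1/2}).\tag{5.9}$$

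Condition on the $U_i$, order those falling in $I_t$, and embed the corresponding $s_{(i)}$ by (S). Let $k(r)$ be the number of inspection times in $(t-\ell,t-\ell+r]$. Since $\sqrt{n\ell}\le n\ell^{1+\beta}$, we have, uniformly in $0\le r\le2\ell$,
$$k(r)=ng(t)r+O_{\mathbb P}(n\ell^{1+\beta}).$$
The conditional variances of the $s_{(i)}$ are $\rho/g(t)+O(\ell^\beta)$. By Kolmogorov's maximal inequality, both $\tau_{k(r)}$ and $\sum_{i\le k(r)}s_{(i)}^2$ are therefore $n\rho r+O_{\mathbb P}(n\ell^{1+\beta})$, uniformly in $r$. The modulus of continuity of Brownian motion then gives
$$\sum_{i\le k(r)}s_{(i)}=B(n\rho r)+O_{\mathbb P}\big((Ln\ell^{1+\beta})^{1/2}\big).$$

Define the increments of $W$ by $\sqrt{n\rho\lambda\varepsilon}\,(W(u)-W(-N))=B(n\rho\lambda\varepsilon(u+N))$. We have $n\rho\lambda\sigma^2\varepsilon^3=4L$. Integration by parts shows that the two sums in (5.9) are
$$2\sqrt L\int v_F\,dW+O_{\mathbb P}\big((L\omega_n)^{1/2}\big)\qquad\text{and}\qquad4L\int v_F^2+O_{\mathbb P}(\omega_n),$$
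uniformly in $F$. □

We can now prove the theorem. Under the prior, given $F$ outside $I_t$, the path $v_F$ has law $Q^{x,y}_{(-N,N]}$, with $x=v_F(-N)$ and $y=v_F(N)$. Since $\ell^{1+\beta}=o(\varepsilon)$, Proposition 3.1 gives a constant $A$ such that $|x|,|y|\le A$ with posterior probability $1-o_{\mathbb P}(1)$. For such boundary values, the Markov property and Lemma 5.6 give, uniformly,
$$\big\|\Pi_n(v_F\in\cdot\mid F\text{ outside }I_t)-G^{x,y}_{(-N,N]}\big\|_{TV}=o_{\mathbb P}(1).\tag{5.10}$$

By Lemma 5.4, the posterior law of $v_F(0)=\Delta(t)/(\sigma\varepsilon)$ is thus within $o_{\mathbb P}(1)$ of $\pi_n$ in total variation. Lemma 5.5 has two consequences. A posterior draw of $v_F(0)$ converges unconditionally in law to $Y$. Two conditionally independent draws differ by $o_{\mathbb P}(1)$.

Finally, $|v_F(0)|\le C/\varepsilon$ always holds. By Proposition 3.1, with probability tending to one, $|v_F(0)|$ is bounded by a constant outside a set of posterior probability $1/n$. That set contributes at most $C/(n\varepsilon^2)\to0$ to the second moment. The posterior variance of $v_F(0)$ therefore tends to zero in probability. Its posterior mean differs from a draw by $o_{\mathbb P}(1)$, and so converges in law to $Y$. □

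### 5.4. Proof of Theorem 3.2

We use the joint law of the data and a posterior draw. Take $A$ from Proposition 3.1, with $[a,b]\subset(\tau,1-\tau)$, and put
$$S_n(t)=\frac1{2\ell}\int_{t-\ell}^{t+\ell}\min\big(\Delta^2/\varepsilon^2,A^2\big).$$
Note that $\ell$ does not depend on $t$. With probability tending to one, the truncation has no effect. By (5.10) and Lemma 5.3 with $\chi(z)=z^2$, we have $S_n(t)\to\sigma(t)^2/12$ in probability for each $t\in[a,b]$.

Let $\omega$ be a continuous weight. Dominated convergence gives $\int_a^bS_n\omega\to\int_a^b\sigma^2\omega/12$ in mean. By Fubini's theorem, $\int_a^bS_n\omega$ differs by $o(1)$ from $\int_a^b\min(\Delta^2/\varepsilon^2,A^2)\,\omega$. This proves the first assertion.

By Proposition 3.1, with probability tending to one, $\varepsilon^{-2}\hat V_n\le A^2+1$ on $[a,b]$. Theorem 3.1 and dominated convergence give $\varepsilon^{-2}\int_a^b\hat V_n\to0$ in probability. Hence $\|F-\hat F_n\|=o_{\mathbb P}(\varepsilon)$, and the limit for $\hat F_n$ follows from the triangle inequality. □

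### 5.5. Proof of Theorem 4.1

We use Theorem 2.1 of Ghosal, Ghosh and van der Vaart (2000) in the following form. Let $e_n\to0$ with $ne_n^2\to\infty$. Suppose that the logarithm of the Hellinger $e_n$-packing number of the model is at most $ne_n^2$. Suppose also that the prior gives mass at least $e^{-Cne_n^2}$ to the densities $p$ with $\mathbb E\log(p_0/p)\le e_n^2$ and $\mathbb E\log^2(p_0/p)\le e_n^2$. Then, for $A$ large, the posterior mass outside the Hellinger ball of radius $Ae_n$ around $p_0$ tends to zero in probability.

The monotone functions with values in $[0,1]$ have $\mathbb L^2$ entropy at most $C/e$ at scale $e$, for every probability measure (van der Vaart and Wellner, 1996, Theorem 2.7.5). Applying this to $\sqrt F$ and $\sqrt{1-F}$ gives the packing condition when $e_n$ is a large multiple of $n^{-1/3}$.

For the prior mass, let $J=\lceil n^{1/3}\rceil$, $c_1=\min_{[0,1]}f_0/4$ and
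$$\mathcal B=\{|\Delta(j/J)|\le c_1/J\text{ for }0\le j\le J\}.$$
On $\mathcal B$ we have $|\Delta|\le C/J$ on $[0,1]$, so both moments of the log-likelihood ratio are at most $C/J^2$. It remains to show that $\mathcal B$ has prior mass at least $e^{-CJ}$.

The event $J\le M\le J+1$ has probability at least $e^{-CJ}$. Given such an $M$, the $J$ cells of $(0,1]$ have a common Dirichlet parameter $a\in[c,2]$. The two outer half-lines have parameters $a_-,a_+$ of order $J$, and $M=Ja+a_-+a_+$. On $\mathcal B$, the inner masses are of order $1/J$ and the outer masses are of order $1$. By Stirling's formula, the logarithm of the Dirichlet density on $\mathcal B$ is
$$(M-a_--a_+)\log J-J(a-1)\log J+O(J)=J\log J+O(J).$$
In the coordinates $F(j/J)$, the set $\mathcal B$ is a cube of volume $(2c_1/J)^{J+1}$. Its conditional probability is therefore at least $e^{-CJ}$.

The posterior thus contracts at the rate $n^{-1/3}$ in Hellinger distance, and hence in $\mathbb L^2([0,1])$. □
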